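\documentclass[reqno,10pt,a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\co}{\colon}
\newcommand{\SSet}{\mathbf{SSet}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\El}{\mathsf{El}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\Path}{\mathsf{Path}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Po}{\mathsf{Po}}
\newcommand{\isEquiv}{\mathsf{isEquiv}}
\newcommand{\refl}{\mathsf{refl}}
\newcommand{\inl}{\mathsf{inl}}
\newcommand{\inr}{\mathsf{inr}}
\newcommand{\glue}{\mathsf{glue}}
\newcommand{\apd}{\mathsf{apd}}
\newcommand{\bd}{\partial\Delta}
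\newcommand{\eps}{\varepsilon}

\title[A constructive simplicial model]{A constructive simplicial model \\ of Univalent Foundations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Working in constructive set theory, we define a model of Martin-L\"of type theory with univalent universes in simplicial sets. This solves a problem to which Gambino and Henry gave a partial solution. A type is a Kan fibration with one additional operation, which turns sections that respect faces into sections that also respect degeneracies. The types are the fibrations of a proper model structure with the Kan--Quillen weak equivalences, and under excluded middle every Kan fibration is a type. All type constructors are strictly stable under substitution and $\Pi$-types satisfy the judgemental $\eta$-rule. The universes need no resizing assumption, and they are closed also under $\mathsf{W}$-types and homotopy pushouts. Finally, we show that the comprehension category of Gambino and Henry can be split over its own base, with strictly stable $\Pi$-types, if and only if weak excluded middle holds for bounded formulas.
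\end{abstract}

\maketitle

\section*{Introduction}

\noindent
\textbf{Context and motivation.} Voevodsky's model of Martin-L\"of type theory with the Univalence Axiom interprets contexts as simplicial sets and types as Kan fibrations~\cite{KL}. Its definition is classical, and for a good reason: Bezem, Coquand and Parmann showed that Kan complexes cannot be proved constructively to be closed under exponentials~\cite{BCP}. The problem of finding a constructive version of this model has therefore remained open, even after the discovery of constructive models in cubical sets~\cite{CCHM}.

Gambino and Henry~\cite{GH} obtained a partial solution from Henry's constructive Kan--Quillen model structure~\cite{Hen,GSS}. Their contexts are the cofibrant simplicial sets, i.e.\ those in which degeneracy is decidable, and their types are the Kan fibrations between these. Their main theorem~\cite[Theorem~8.1]{GH} equips the resulting comprehension category with the usual type constructors and a univalent universe. It does not give a model of type theory, since the constructors do not commute strictly with substitution. In particular, the $\Pi$-types are only weakly stable. They also satisfy the $\eta$-rule only propositionally, and the universe is shown to be closed under them using a resizing axiom. Gambino and Henry ask whether their comprehension category can be split, and whether it supports further inductive and higher inductive types.

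There has been progress in three directions since then. Bocquet~\cite{Boc} strictifies weakly stable structure in general, at the price of making the computation rules propositional. Van den Berg and Faber~\cite{BF} introduce effective Kan fibrations of simplicial sets, which are local and closed under dependent products, but for which, to our knowledge, no fibrant univalent universe has been constructed. Finally, there are now constructive cubical models which classically present the homotopy theory of spaces~\cite{ACCRS,CS}, and Sattler has announced a model of modal cubical types which does so constructively~\cite{Sat25}, see also~\cite{CHS}. These last models are not defined in simplicial sets.

\smallskip
\noindent
\textbf{Main results.} We define a strict model whose contexts are all simplicial sets. Its types are Kan fibrations equipped with an operation that we call a \emph{rectifier} (Definition~\ref{def:type}). We prove the following, all constructively.
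\begin{itemize}
\item Theorem~\ref{thm:model}: the types are the fibrations of a proper cartesian model structure with the Kan--Quillen weak equivalences. Under excluded middle, it is the Kan--Quillen model structure.
\item Theorem~\ref{thm:formers}: the types support strictly stable $0$, $1$, $\mathbb{N}$, $+$, $\Sigma$, $\Pi$ and $\Id$, with judgemental computation rules, and judgemental $\eta$-rules for $\Sigma$ and $\Pi$.
\item Theorems~\ref{thm:fibrant} and~\ref{thm:univalent}: for every inaccessible set, the simplicial set classifying all small types is a type and is univalent. No resizing is needed.
\item Theorems~\ref{thm:W} and~\ref{thm:pushouts}: the model has strictly stable $\mathsf{W}$-types and homotopy pushouts, and the universes are closed under them.
\item Theorem~\ref{thm:wlem}: the comprehension category of~\cite{GH} can be split over its own base, with strictly stable $\Pi$-types, if and only if $\neg\varphi\vee\neg\neg\varphi$ holds for all bounded formulas $\varphi$.
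\end{itemize}
The first four results, summarised in Theorem~\ref{thm:main}, give a constructive version of Voevodsky's model. The last shows that the contexts or the types of~\cite{GH} had to be changed in order to obtain one.

\smallskip
\noindent
\textbf{Novel aspects.} Filling horns one at a time produces maps that commute with faces. Excluded middle is needed only to make these maps commute with degeneracies as well. A rectifier performs this second step, and we take it as structure. Unlike a uniform choice of prism fillers~\cite{GS}, it is specified over one simplex at a time, and so types have a classifier. The same two steps settle the coherence problem (Theorem~\ref{thm:coherence}), and a version of them for types rather than terms proves that the universe is fibrant and closed under pushouts.

Several ideas come from earlier work. Shulman~\cite{Shu} obtains local structure on injective fibrations of diagrams by describing them as pointwise fibrations with a retraction from a cobar construction, and cubical versions appear in~\cite{CRS,CHS}. Our definition follows this pattern for the forgetful functor to semisimplicial sets, where one application of the monad turns out to be enough. That functor is central in~\cite{Hen}, its right adjoint is studied in~\cite[Section~12]{GHSS}, and semisimplicial sets are also used to correct the homotopy theory of a cubical model in~\cite{Sat25}. We use the factorisation through partial elements of~\cite{CCHM,GS} and Swan's construction of identity types~\cite{Swan,CCHM}. Our proof of the weak equivalence extension property follows~\cite{KL,Sat17,GH}.

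\smallskip
\noindent
\textbf{Outline of the paper.} Section~\ref{sec:prelim} collects background. Section~\ref{sec:types} defines the types and their model structure. Section~\ref{sec:stable} proves the coherence theorem, which Section~\ref{sec:formers} applies to the basic type constructors. Sections~\ref{sec:eep} and~\ref{sec:universe} treat the universes and Section~\ref{sec:inductive} treats $\mathsf{W}$-types and pushouts. Section~\ref{sec:split} returns to the comprehension category of~\cite{GH}, and Section~\ref{sec:conclusion} concludes.

\smallskip
\noindent
\textbf{Remarks on constructivity.} Our metatheory is CZF~\cite{AR}. For each universe of the type theory we assume one inaccessible set $\mathsf{u}$. We use only that $\mathsf{u}$ is regular and is a model of CZF, and we call its elements \emph{small}. For $\mathsf{W}$-types, and only for them, we assume that $\mathsf{W}$-types of sets exist and that $\mathsf{u}$ is closed under them.

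We follow the convention of~\cite{Hen,GSS} that an assertion of the form `for all \dots\ there is \dots' provides a function, possibly a class function, choosing witnesses. Thus fibrations and weak equivalences come with witnesses, and the axioms of a model structure are operations on these. No compatibility between the choices is assumed unless we say so.

\section{Preliminaries}
\label{sec:prelim}

Simplicial operators act on the right, and we identify $x\in X_n$ with a map $x\co\Delta[n]\to X$. The letter $\delta$ always denotes a face operator, i.e.\ an injective map of $\Delta$. A \emph{decidable inclusion} is a levelwise complemented monomorphism. Decidable inclusions are closed under composition, pullbacks, pushouts, retracts and finite unions. Our starting point is the following result.

\begin{theorem}[{\cite[Theorem~1.1]{Hen}, see also~\cite{GSS}}]
\label{thm:KQ}
There is a proper cartesian model structure on $\SSet$ whose fibrations are the maps with horn fillers, and whose trivial fibrations are the maps with boundary fillers. Its cofibrations are the decidable inclusions $Y\subseteq X$ such that degeneracy is decidable for the simplices of $X$ not in $Y$. \qed
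\end{theorem}

We call its (trivial) fibrations \emph{(trivial) Kan fibrations}. Unless qualified, the words \emph{cofibration}, \emph{cofibrant} and \emph{weak equivalence} refer to this model structure. A map is \emph{acyclic} if it is a weak equivalence. The factorisations are given by the small object argument and are functorial. We use Ken Brown's lemma, the gluing lemma and Whitehead's theorem for model categories~\cite{Hov}, whose proofs are explicit constructions.

\begin{lemma}
\label{lem:local-weq}
Let $f$ be a map between Kan fibrations over $X$.
\begin{enumerate}[(i)]
\item If $f$ is acyclic, then so is its pullback along any map $Y\to X$.
\item If the pullback of $f$ along every simplex of $X$ is acyclic, then so is $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(i) is an instance of Ken Brown's lemma. For~(ii), write $f=qj$ with $j$ acyclic and $q$ a Kan fibration. By~(i) and 3-for-2, the pullback of $q$ along each simplex of $X$ is a trivial Kan fibration. Every boundary filling problem for $q$ lies over a simplex of $X$, so $q$ is a trivial Kan fibration.
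\end{proof}

A \emph{semisimplicial map} between simplicial sets is a levelwise function commuting with face operators. Let $LX$ be obtained by forgetting the degeneracies of $X$ and adding them again freely. (This is not the functor $\mathbb{L}$ of~\cite{GH}.) Its $n$-simplices are the pairs $(x,\sigma)$ with $x\in X_k$ and $\sigma\co[n]\to[k]$ surjective, and the non-degenerate ones are the $\langle x\rangle=(x,1)$. Thus $LX$ is the colimit of the diagram of representables indexed by the simplices of $X$ and the face operators. Maps $LX\to Y$ correspond to semisimplicial maps $X\to Y$, and we write $\eps\co LX\to X$ for the map corresponding to the identity. The functor $L$ acts on semisimplicial maps. As an endofunctor of $\SSet$, it preserves colimits and sends decidable inclusions to cofibrations. The next lemma is essentially contained in~\cite[Section~2.2]{Hen}.

\begin{lemma}
\label{lem:L} \hfill
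\begin{enumerate}[(i)]
\item If a semisimplicial map $e\co X\to Y$ between simplicial sets has boundary fillers, then $Le$ is acyclic.
\item The map $\eps\co LX\to X$ is acyclic for every $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), induction on dimension shows that $e$ lifts against all decidable inclusions of semisimplicial sets. In particular, it has a semisimplicial section $s$. The non-degenerate simplices of $LX\times\Delta[1]$ are the $((x,\sigma),\alpha)$ with $\sigma$ and $\alpha$ jointly injective. They are closed under faces, so they form a semisimplicial set $C$ which freely generates $LX\times\Delta[1]$. Its two ends form a decidable subobject $X+X\subseteq C$. Let $p\co C\to X$ send $((x,\sigma),\alpha)$ to $x\sigma$, and lift $ep$ along $e$ to a map $C\to X$ which is $(1,se)$ on $X+X$. This induces a homotopy from $1_{LX}$ to $Ls\circ Le$. Hence $Le$ is a homotopy equivalence between cofibrant objects.

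For~(ii), first let $X=\Delta[n]$. Appending the vertex $n$ to each simplex of $\Delta[n]$ defines a retraction of the cone $L\Delta[n]\star\Delta[0]$ onto $L\Delta[n]$. So $L\Delta[n]$ is contractible and $\eps$ is acyclic. Since $L$ preserves colimits and cofibrations, the claim follows for cofibrant $X$ by the usual induction on skeleta. For general $X$, take a trivial Kan fibration $X'\to X$ with $X'$ cofibrant and use~(i) and 3-for-2.
\end{proof}

\begin{corollary}
\label{cor:union} \hfill
\begin{enumerate}[(i)]
\item A decidable inclusion $j$ is acyclic if and only if $Lj$ is a trivial cofibration.
\item Let $C\subseteq D$ be a decidable inclusion over $X$ and let $Y\subseteq X$ be decidable. If $C\subseteq D$ and its restriction $C|_Y\subseteq D|_Y$ are acyclic, then so is $C\cup D|_Y\subseteq D$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part~(i) follows from Lemma~\ref{lem:L}. It implies that acyclic decidable inclusions are closed under pushout. So $C\subseteq C\cup D|_Y$ is acyclic, and~(ii) follows by 3-for-2.
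\end{proof}

In order to have strict substitution, we work with families instead of maps. A \emph{family} $A$ over $\Gamma$ is a presheaf on the category of elements of $\Gamma$. It consists of sets $A(\gamma)$, for $\gamma\in\Gamma_n$, and functorial restriction maps $A(\gamma)\to A(\gamma\theta)$, written $a\mapsto a\theta$. We write $\Gamma.A\to\Gamma$ for its projection, $A[h]$ for its substitution along $h\co X\to\Gamma$, and $A|_Y$ for its restriction to $Y\subseteq\Gamma$. Families over $\Gamma$ form a category equivalent to $\SSet_{/\Gamma}$, and we transfer homotopical terminology along this equivalence. A family is \emph{Kan} if its projection is a Kan fibration, and \emph{small} if all the sets $A(\gamma)$ are small. We also regard a simplicial set $K$ as the constant family with projection $\Gamma\times K\to\Gamma$.

Families and their sections form the \emph{presheaf model} of extensional type theory~\cite{Hof}. It has strictly stable $0$, $1$, $\mathbb{N}$, $+$, $\Sigma$, $\Pi$ and extensional equality types.

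\section{Rectified fibrations}
\label{sec:types}

We now define the types of our model and identify them with the fibrations of a second model structure on $\SSet$. This needs two constructions on families.

First, for a family $F$ over $L\Gamma$ and $\gamma\in\Gamma_n$, let $\Psi F(\gamma)$ be the set of sections of $F[L\gamma]$. Its elements are the functions $z$ assigning to each $\theta\co[m]\to[n]$ an element $z(\theta)\in F(\langle\gamma\theta\rangle)$, such that $z(\theta\delta)=z(\theta)\delta$. Setting $(z\alpha)(\theta)=z(\alpha\theta)$ makes $\Psi F$ a family over $\Gamma$. The functor $\Psi$ is right adjoint to $L\co\SSet_{/\Gamma}\to\SSet_{/L\Gamma}$, and $(\Psi F)[h]=\Psi(F[Lh])$.

A \emph{semisection} of a family $A$ over $\Gamma$ is a section of $A[\eps]$, that is, a choice of elements $t(\gamma)\in A(\gamma)$ such that $t(\gamma\delta)=t(\gamma)\delta$ for all face operators $\delta$. We put $TA=\Psi(A[\eps])$, so that $TA(\gamma)$ is the set of semisections of $A[\gamma]$. There is a natural map $\eta\co A\to TA$ given by $\eta(a)(\theta)=a\theta$.

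Secondly, for a map of families $f\co A\to B$, let $M_f(\gamma)$ be the set of triples $(S,a,b)$, where $S\subseteq\Delta[n]$ is decidable, $a$ is a section of $A[\gamma]$ over $S$, and $b\in B(\gamma)$ satisfies $f(a(\theta))=b\theta$ for $\theta\in S$. Then $f$ factors as
\[
A\xrightarrow{\ m\ }M_f\longrightarrow B,\qquad m(a)=(\Delta[n],a,f(a)).
\]

\begin{lemma}
\label{lem:M}
The map $m$ is a decidable inclusion, and $M_f\to B$ has the right lifting property against all decidable inclusions. In particular, $M_f\to B$ is a trivial Kan fibration.
\end{lemma}

\begin{proof}
The map $m$ is injective, and its image is defined by the decidable condition $1_{[n]}\in S$. A lift of a map $X\to\Gamma.B$ to $\Gamma.M_f$ amounts to a decidable $Z\subseteq X$ together with a lift to $\Gamma.A$ defined on $Z$. If $Y\subseteq X$ is decidable, then such data for $Y$ are also such data for $X$.
\end{proof}

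We write $EA=M_\eta$. Thus $EA(\gamma)$ can be identified with the set of pairs $(S,t)$, where $S\subseteq\Delta[n]$ is decidable and $t$ is a semisection of $A[\gamma]$ whose restriction to $S$ is a section. The constructions $T$, $M$ and $E$ are functorial, commute strictly with substitution and preserve smallness.

\begin{definition}
\label{def:type}
A \emph{rectifier} on a family $A$ is a map of families $\rho\co EA\to A$ such that $\rho m=1_A$. A \emph{type}, or \emph{rectified fibration}, over $\Gamma$ is a family $A$ equipped with a rectifier and with \emph{horn fillers}, i.e.\ a function assigning to each $\gamma\in\Gamma_n$ and each section of $A[\gamma]$ over a horn $\Lambda^k[n]$ an element of $A(\gamma)$ extending it.
\end{definition}

No condition relates the horn fillers to each other or to the rectifier. The \emph{terms} of a type are the sections of its underlying family, and maps between types are arbitrary maps of families.

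Let $A$ have a rectifier, let $Y\subseteq\Gamma$ be decidable, and let $t$ be a semisection of $A$ which is a section over $Y$. Then $\gamma\mapsto(\gamma^{-1}Y,t[\gamma])$ is a section of $EA$. Hence
\begin{equation}
\label{equ:rectify}
\rho(Y,t)(\gamma)=\rho(\gamma^{-1}Y,t[\gamma])
\end{equation}
defines a section of $A$. It agrees with $t$ on $Y$, and its formation commutes with substitution.

\begin{remark}
\label{rem:local}
Both pieces of structure are indexed by the simplices of $\Gamma$, and substitution acts on them by precomposition. So types and terms form a category with families or, equivalently, a split full comprehension category over $\SSet$. Moreover, a type $A$ over $\Gamma$ is the same as a system of types $A_\gamma$ over $\Delta[n]$, for $\gamma\in\Gamma_n$, such that $A_\gamma[\theta]=A_{\gamma\theta}$. Indeed, the value, the horn fillers and the rectifier of $A$ at $\gamma$ are those of $A_\gamma$ at $1_{[n]}$. It follows that strictly compatible types over the objects of a diagram glue to a unique type over its colimit.
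\end{remark}

\begin{lemma}
\label{lem:eta}
If $A$ is Kan, then $\eta\co A\to TA$ and $m\co A\to EA$ are acyclic.
\end{lemma}

\begin{proof}
The formula $e(\gamma,t)=(\gamma,t(1))$ defines a semisimplicial map $e\co\Gamma.TA\to\Gamma.A$ with $e\eta=1$. We show that $e$ has boundary fillers. Then $Le$, $L\eta$ and $\eta$ are acyclic by Lemma~\ref{lem:L}, and $m$ is acyclic by Lemma~\ref{lem:M}.

Regard $\Delta[n]$ as the subobject of $L\Delta[n]$ generated by $\langle 1_{[n]}\rangle$. It meets $L\bd[n]$ in $\bd[n]$. A boundary filling problem for $e$ consists of an element $a\in A(\gamma)$ and a section of $TA[\gamma]$ over $\bd[n]$ lying over the boundary of $a$. By adjointness, this is a section of $A[\gamma\eps]$ over the domain of the cofibration
\[
\Delta[n]\cup L\bd[n]\subseteq L\Delta[n],
\]
and a filler is an extension to $L\Delta[n]$. So it suffices to show that this cofibration is acyclic. The cofibrations $\bd[n]\subseteq L\bd[n]$ and $\Delta[n]\subseteq L\Delta[n]$ are sections of $\eps$, hence acyclic. The pushout $\Delta[n]\subseteq\Delta[n]\cup L\bd[n]$ of the first is then acyclic, and we conclude by 3-for-2.
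\end{proof}

Call a map an \emph{injective fibration} if it has the right lifting property against all acyclic decidable inclusions.

\begin{proposition}
\label{prop:types}
A family admits the structure of a type if and only if its projection is an injective fibration.
\end{proposition}

\begin{proof}
Let $A$ be a type. Since types are closed under substitution, it suffices to extend a section $s$ of $A$ along an acyclic decidable inclusion $Y\subseteq\Gamma$. The map $LY\to L\Gamma$ is a trivial cofibration and $A[\eps]$ is Kan, so $s$ extends to a semisection $t$. Then $\rho(Y,t)$ is the required section.

Conversely, an injective fibration has horn fillers. By Lemma~\ref{lem:eta}, $m\co A\to EA$ is then an acyclic decidable inclusion, and extending $1_A$ along it gives a rectifier.
\end{proof}

\begin{lemma}
\label{lem:Psi}
If $F$ is a Kan family over $L\Gamma$, then $\Psi F$ is an injective fibration over $\Gamma$. Moreover, $\Psi$ preserves weak equivalences between Kan families.
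\end{lemma}

\begin{proof}
The first claim follows from Corollary~\ref{cor:union}(i) by adjointness. Since $L$ preserves cofibrations, $\Psi$ preserves trivial Kan fibrations, and Ken Brown's lemma gives the second claim.
\end{proof}

\begin{theorem}
\label{thm:model}
There is a proper cartesian model structure on $\SSet$, with functorial factorisations, whose cofibrations are the decidable inclusions, whose fibrations are the injective fibrations and whose weak equivalences are those of Theorem~\ref{thm:KQ}. The identity is a Quillen equivalence between the two model structures, also on every slice. Under excluded middle they coincide.
\end{theorem}

\begin{proof}
Closure under retracts and 3-for-2 are clear. Lemma~\ref{lem:M} factors every map as a decidable inclusion followed by an acyclic injective fibration. For the other factorisation, first factor $X\to\Gamma$ as a trivial cofibration $X\to\Gamma.A$ followed by the projection of a Kan family $A$, and then form
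\begin{equation}
\label{equ:fact}
X\longrightarrow\Gamma.A\xrightarrow{\ m\ }\Gamma.EA\longrightarrow\Gamma.TA\longrightarrow\Gamma.
\end{equation}
The first two maps are acyclic decidable inclusions, by Lemma~\ref{lem:eta}. The last two are injective fibrations, by Lemmas~\ref{lem:M} and~\ref{lem:Psi}.

One lifting axiom holds by definition. For the other, let $f$ be an acyclic injective fibration and write $f=qm$ as in Lemma~\ref{lem:M}. Then $m$ is acyclic, so it lifts against $f$. Hence $f$ is a retract of $q$ and lifts against all decidable inclusions.

The model structure is left proper since every map $0\to X$ is a decidable inclusion, and right proper since injective fibrations are Kan fibrations. Next, if $j$ is acyclic then so is $j\times X$, for every $X$. Indeed, trivial Kan fibrations are closed under products, so cofibrant replacement reduces us to cofibrant objects, where Theorem~\ref{thm:KQ} and Ken Brown's lemma apply. The pushout product property now follows by applying Corollary~\ref{cor:union}(ii) to $j\times X$ over $X$. The remaining claims hold because every cofibration is a decidable inclusion, and conversely under excluded middle.
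\end{proof}

We call this the \emph{injective} model structure. If $X$ and $\Gamma$ are levelwise small, the factorisation~\eqref{equ:fact} can be carried out inside $\mathsf{u}$, so that $EA$ is small.

\section{Stability under substitution}
\label{sec:stable}

The lifts provided by a model structure need not commute with substitution. In this section we use rectifiers to find lifts that do.

By an \emph{input} over $\Gamma$ we mean a finite list of families, types and sections, as in the premises of an inference rule: for example, a type $A$ over $\Gamma$ and a type $B$ over $\Gamma.A$. A map $h\co X\to\Gamma$ takes an input $d$ over $\Gamma$ to an input $d[h]$ over $X$, strictly functorially. A construction $d\mapsto C_d$, defined on all inputs of a given kind, is \emph{stable} if $C_{d[h]}=C_d[h]$. For types, this equality includes the horn fillers and the rectifier.

Let $C\subseteq D$ be a decidable inclusion of families over $\Gamma$, let $B$ be a family over $\Gamma.D$, and let $b$ be a section of $B$ over $\Gamma.C$. We write $\Ext(D,B,b)\subseteq\Pi_DB$ for the family whose value at $\gamma\in\Gamma_n$ is the set of sections of $B[\gamma]$ over $\Delta[n].D[\gamma]$ that extend $b[\gamma]$.

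\begin{lemma}
\label{lem:rectifiers}
The following families have rectifiers which commute with substitution:
\begin{enumerate}[(i)]
\item $\Psi F$, for any family $F$ over $L\Gamma$;
\item $M_f$, for any $f\co A\to B$ where $B$ has a rectifier;
\item $\Ext(D,B,b)$, where $B$ has a rectifier.
\end{enumerate}
In particular, $TA$ and $EA$ have stable rectifiers.
\end{lemma}

\begin{proof}
In each case, let $t$ be a semisection over $\gamma\in\Gamma_n$ which is a section over the decidable subobject $S\subseteq\Delta[n]$.

For~(i), put $\rho(S,t)(\theta)=t(\theta)(1)$. This lies in $\Psi F(\gamma)$ because $t(\theta\delta)(1)=t(\theta)(\delta)=t(\theta)(1)\delta$. If $t=\eta(z)$, it equals $z$.

For~(ii), let $t_B$ be the image of $t$ in $B$. As in Lemma~\ref{lem:M}, the section $t|_S$ amounts to a decidable $Z\subseteq S$ and a section $a$ of $A[\gamma]$ over $Z$ with $fa=t_B|_Z$. Put $\rho(S,t)=(Z,a,\rho_B(S,t_B))$. This lies in $M_f(\gamma)$ because $\rho_B(S,t_B)$ agrees with $t_B$ on $S$. If $S=\Delta[n]$, it equals $t(1)$.

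For~(iii), let $X=\Delta[n].D[\gamma]$, whose simplices are the pairs $(\theta,x)$ with $x\in D(\gamma\theta)$. Put $t'(\theta,x)=t(\theta)(1,x)$. Whenever $t(\theta\alpha)=t(\theta)\alpha$, we have
\[
t'(\theta\alpha,x\alpha)=t(\theta)(\alpha,x\alpha)=t'(\theta,x)\alpha.
\]
So $t'$ is a semisection of $B[\gamma]$ over $X$, and it is a section where $\theta\in S$. Where $x\in C(\gamma\theta)$, it agrees with $b$. Hence $t'$ is a section over the union $Y\subseteq X$ of these two decidable subobjects. Put $\rho(S,t)=\rho_B(Y,t')$, as in~\eqref{equ:rectify}. This section extends $b[\gamma]$. If $S=\Delta[n]$, then $Y=X$ and $\rho(S,t)=t'=t(1)$.

The three formulas commute with restriction along every operator $[m]\to[n]$, so they define maps of families. They depend only on the data substituted along $\gamma$, so they commute with substitution.
\end{proof}

\begin{theorem}
\label{thm:coherence}
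Fix a kind of input.
\begin{enumerate}[(i)]
\item If a stable family $C_d$ has horn fillers for every $d$, then it has stable horn fillers. The same holds for boundary fillers.
\item If a stable family $C_d$ has a stable rectifier, and has boundary fillers for every $d$, then it has a stable section.
\item Let $C_d\subseteq D_d$ be a stable decidable inclusion of families which is acyclic for every $d$. Let $B_d$ be a stable type over $\Gamma.D_d$. Then every stable section $b_d$ of $B_d$ over $\Gamma.C_d$ has a stable extension to $\Gamma.D_d$.
\end{enumerate}
\end{theorem}

\begin{proof}
For~(i), define the fillers of $C_d$ at $\gamma\in\Gamma_n$ to be the given fillers of $C_{d[\gamma]}=C_d[\gamma]$ at $1_{[n]}$. They are stable since $d[h][x]=d[hx]$.

For~(ii), take stable boundary fillers. By recursion on the dimension of $\gamma$, let $t_d(\gamma)$ be the filler of the boundary formed by the $t_d(\gamma\delta)$, for $\delta$ a proper face. We do not ask whether $\gamma$ is degenerate. This defines a semisection $t_d$, and $t_{d[h]}=t_d[h]$ by induction on dimension. Hence $\rho(\varnothing,t_d)$ is a stable section.

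For~(iii), we apply~(ii) to $\Ext(D_d,B_d,b_d)$, which has a stable rectifier by Lemma~\ref{lem:rectifiers}. To fill a boundary at $\gamma\in\Gamma_n$ is to extend a section of $B_{d[\gamma]}$ along
\[
C_{d[\gamma]}\cup D_{d[\gamma]}|_{\bd[n]}\subseteq D_{d[\gamma]}.
\]
This inclusion is acyclic by Corollary~\ref{cor:union}(ii), using the hypothesis for the input $d[\gamma]$ and for its restriction to $\bd[n]$. So the extension exists by Proposition~\ref{prop:types}.
\end{proof}

By part~(i), a stable family which is Kan and has a stable rectifier is a stable type. We use this without further mention.

\section{$\Pi$-types, $\Sigma$-types and identity types}
\label{sec:formers}

Apart from identity types, the basic constructors are those of the presheaf model, so we need only make the resulting families into types. For identity types we start from paths.

Let $B$ be a type over $\Gamma\times\Delta[1]$, with sections $b_0$ and $b_1$ over the two ends. Using $\bd[1]\subseteq\Delta[1]$, we define
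\[
\Path_B(b_0,b_1)=\Ext(\Delta[1],B,[b_0,b_1]).
\]
This family is Kan by the pushout product property, so it is a stable type by Lemma~\ref{lem:rectifiers}(iii). When $B$ comes from a type $A$ over $\Gamma$, we write $\Path_A(a_0,a_1)$. The inclusion of the constant paths need not be decidable. Following Swan, we therefore let
\[
\Id_A(a_0,a_1)=M_c,
\]
where $c\co\mathsf{Eq}_A(a_0,a_1)\to\Path_A(a_0,a_1)$ is the constant path map on the extensional equality type. An element of $\Id_A(a_0,a_1)$ over $\gamma\in\Gamma_n$ is thus a path, together with a decidable $S\subseteq\Delta[n]$ over which it is constant. The term $\refl$ is the constant path with $S=\Delta[n]$.

\begin{theorem}
\label{thm:formers}
Types support strictly stable $0$, $1$, $\mathbb{N}$, $+$, $\Pi$, $\Sigma$ and $\Id$. All computation rules, and the $\eta$-rules for $\Pi$ and $\Sigma$, hold judgementally.
\end{theorem}

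\begin{proof}
The simplicial sets $\Lambda^k[n]$ and $L\Delta[n]$ are connected. So a horn or a semisection over a simplex is constant in the families $0$, $1$ and $\mathbb{N}$, and lies in a single summand of $A+B$. This gives stable horn fillers and rectifiers in these four cases.

Let $A$ be a type over $\Gamma$ and $B$ a type over $\Gamma.A$. The family $\Pi_AB$ has a stable rectifier by Lemma~\ref{lem:rectifiers}(iii), applied to $0\subseteq A$. To fill a horn at $\gamma$ is to extend a section of $B[\gamma]$ along
\[
\Lambda^k[n].A[\gamma]\subseteq\Delta[n].A[\gamma].
\]
This decidable inclusion is acyclic by right properness, so Proposition~\ref{prop:types} applies.

The family $C=\Sigma_AB$ is Kan, so $m\co C\to EC$ is a stable acyclic decidable inclusion. By Theorem~\ref{thm:coherence}(iii), the first projection $C\to A$ extends stably to a map $a\co EC\to A$. By the same result, the second projection extends stably to a section $b$ of $B[a]$. The pair $(a,b)$ is a stable rectifier on $C$.

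In all these cases, the introduction and elimination rules and their equations are inherited from the presheaf model.

Finally, $\Id_A(a_0,a_1)$ is a stable type by Lemmas~\ref{lem:M} and~\ref{lem:rectifiers}(ii). Consider the maps
\begin{equation}
\label{equ:refl}
A\xrightarrow{\ \refl\ }\Sigma_{x,y:A}\Id_A(x,y)\longrightarrow\Sigma_{x,y:A}\Path_A(x,y)\longrightarrow A,
\end{equation}
the last of which takes the source of a path. The first is a decidable inclusion, with image defined by $S=\Delta[n]$. The other two are trivial Kan fibrations, by Lemma~\ref{lem:M} and the pushout product property. The composite is the identity, so $\refl$ is acyclic. Theorem~\ref{thm:coherence}(iii) now gives a stable eliminator $\mathsf{J}$, and its computation rule says exactly that it is an extension.
\end{proof}

We next compare the type-theoretic and the homotopical notions of equivalence. Let $\isEquiv(f)$ be the type asserting that $f$ has a left and a right homotopy inverse~\cite[Section~4.3]{HoTT}.

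\begin{proposition}
\label{prop:equiv} \hfill
\begin{enumerate}[(i)]
\item A map $f$ between types over $\Gamma$ is acyclic if and only if $\isEquiv(f)$ has a term. In particular, a type is contractible if and only if its projection is acyclic.
\item Function extensionality holds, with a stable witness.
\item If $f$ is acyclic, then $\isEquiv(f)$ has boundary fillers.
\end{enumerate}
\end{proposition}

\begin{proof}
In the injective model structure on $\SSet_{/\Gamma}$, types are fibrant and all objects are cofibrant. By~\eqref{equ:refl}, $\Sigma_{x,y:A}\Id_A(x,y)$ is a path object for $A$. So type-theoretic homotopies are right homotopies, and~(i) is Whitehead's theorem.

For~(ii), it suffices to show stably that $C=\Pi_AB$ is contractible when $B$ is~\cite[Theorem~4.9.5]{HoTT}. The functor $\Pi_A$ preserves acyclic injective fibrations, because pullback preserves decidable inclusions. So the projection of $C$ is acyclic. By~\eqref{equ:refl} and 3-for-2, so is the projection of each $\Id_C(c_0,c_1)$. Theorem~\ref{thm:coherence}(ii) gives stable terms of these types, and hence a stable proof that $C$ is contractible.

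For~(iii), function extensionality implies that $\isEquiv(f)$ is a proposition~\cite[Theorem~4.3.2]{HoTT}. It has a term by~(i), so it is contractible and its projection is a trivial Kan fibration.
\end{proof}

\section{The weak equivalence extension property}
\label{sec:eep}

We need a form of this property in which the extension restricts to the given type on the nose, structure included. The first half of the proof is the argument of~\cite{KL,Sat17} and~\cite[Proposition~5.2]{GH}, now without cofibrancy hypotheses. The second half is a realignment argument of the kind used in~\cite{OP,Shu}.

\begin{theorem}
\label{thm:eep}
Let $j\co Y\subseteq X$ be a decidable inclusion, $A$ a type over $Y$, $B$ a type over $X$, and $u\co A\to B|_Y$ a weak equivalence. There are a type $\bar A$ over $X$ and a weak equivalence $v\co\bar A\to B$ such that:
\begin{enumerate}[(i)]
\item $\bar A|_Y=A$ as types, and $v|_Y=u$;
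\item maps of families $Z\to\bar A$ correspond to maps $Z\to B$ together with a lift of $Z|_Y\to B|_Y$ along $u$;
\item $\bar A$ is small if $A$ and $B$ are small.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G_u=B\times_{\Pi_j(B|_Y)}\Pi_jA$, with projection $v\co G_u\to B$. This family satisfies~(ii) and~(iii), and $G_u|_Y\cong A$ over $B|_Y$ since $j$ is monic. We claim that $v$ is acyclic and that $G_u$ is an injective fibration over $X$. Factor $u=u_2u_1$, with $u_1$ an acyclic decidable inclusion and $u_2$ an acyclic injective fibration. By~(ii), $G_u$ is obtained by applying the construction first to $u_2$ and then to $u_1\co A\to G_{u_2}|_Y$. So we may treat the two cases separately.

If $u$ is an acyclic injective fibration, then so is $\Pi_ju$, since $j^*$ preserves decidable inclusions. Hence so is its pullback $v$, and the claim follows.

Now let $u$ be an acyclic decidable inclusion. Extending $1_A$ along $u$ gives a retraction $r\co B|_Y\to A$. Lifting against the pushout product of $u$ with $\bd[1]\subseteq\Delta[1]$ gives a homotopy $H$ over $Y$ from the identity to $ur$, constant on $A$. The family $G_u\subseteq B$ consists of those $b\in B(x)$ such that $b\delta$ lies in $A$ whenever $x\delta\in Y$. This is a finite conjunction of decidable conditions. We can therefore lift against the pushout product of $\{0\}\subseteq\Delta[1]$ with $G_u\cup B|_Y\subseteq B$. This gives a homotopy $\Delta[1]\times B\to B$ over $X$ which starts at the identity, is constant on $G_u$ and extends $H$. Its other end maps $B|_Y$ into $A$, so it factors through $G_u$ by~(ii). Thus $G_u$ is a deformation retract of $B$ over $X$, which proves the claim.

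It remains to obtain~(i). Put $\bar A(x)=A(x)$ if $x\in Y$ and $\bar A(x)=G_u(x)$ otherwise, and transport the restriction maps of $G_u$ along the bijections $\bar A(x)\cong G_u(x)$. Then $\bar A$ is an injective fibration and $\bar A|_Y=A$ as families. At simplices in $Y$ we use the horn fillers of $A$, and elsewhere those of $G_u$. By Lemma~\ref{lem:eta} and Corollary~\ref{cor:union}(ii), the decidable inclusion
\[
\bar A\cup(E\bar A)|_Y\subseteq E\bar A
\]
is acyclic. Since $(E\bar A)|_Y=EA$, the identity of $\bar A$ and the rectifier of $A$ define a map from its domain to $\bar A$. An extension of this map is a rectifier on $\bar A$ which restricts to that of $A$.
\end{proof}

\section{Fibrancy and univalence of the universe}
\label{sec:universe}

Fix an inaccessible set $\mathsf{u}$. As in~\cite{HS}, let $\U_n$ be the set of small types over $\Delta[n]$, with operators acting by substitution. By Remark~\ref{rem:local}, there is a small type $\El$ over $\U$ such that $a\mapsto\El[a]$ is a bijection between maps $\Gamma\to\U$ and small types over $\Gamma$. We prove that $\U$ is a type in two steps, first filling horns and then using $\Psi$ to deal with degeneracies.

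\begin{theorem}
\label{thm:fibrant}
Small types extend along acyclic decidable inclusions. Hence $\U$ is a type over $1$.
\end{theorem}

\begin{proof}
First let $A$ be a small type over $\Lambda^k[n]$. Applying~\eqref{equ:fact} to $\Lambda^k[n].A\to\Delta[n]$ gives a small type $B$ over $\Delta[n]$ and a weak equivalence $\Lambda^k[n].A\to\Delta[n].B$. The inclusion $\Lambda^k[n].B\subseteq\Delta[n].B$ is acyclic by right properness, so $A\to B|_{\Lambda^k[n]}$ is acyclic. Theorem~\ref{thm:eep} then extends $A$ to a small type over $\Delta[n]$. Thus $\U$ is a Kan complex.

Now let $Y\subseteq X$ be any acyclic decidable inclusion and $A$ a small type over $Y$. Since $LY\to LX$ is a trivial cofibration and $\U$ is a Kan complex, $A[\eps]$ extends to a small type $F$ over $LX$. The family $\Psi F$ over $X$ is small, and it is a type by Lemma~\ref{lem:Psi} and Proposition~\ref{prop:types}. As families,
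\[
(\Psi F)|_Y=\Psi(F|_{LY})=\Psi(A[\eps])=TA.
\]
By Lemma~\ref{lem:eta}, $\eta\co A\to(\Psi F)|_Y$ is a weak equivalence. Theorem~\ref{thm:eep} extends $A$ to a small type over $X$. So $\U\to1$ is an injective fibration, and Proposition~\ref{prop:types} applies.
\end{proof}

\begin{theorem}
\label{thm:univalent}
The universe $(\U,\El)$ satisfies the Univalence Axiom.
\end{theorem}

\begin{proof}
By~\cite[Theorem~5.8.2]{HoTT}, it suffices to show that, in the context $b:\U$, the type
\[
\Sigma_{a:\U}\,\Sigma_{f:\El(a)\to\El(b)}\,\isEquiv(f)
\]
is contractible. By Proposition~\ref{prop:equiv}(i), it suffices to give it boundary fillers. A boundary filling problem consists of a small type $B$ over $\Delta[n]$, a small type $A$ over $\bd[n]$, a map $u\co A\to B|_{\bd[n]}$ and a term $w$ of $\isEquiv(u)$. The map $u$ is acyclic by Proposition~\ref{prop:equiv}(i). So Theorem~\ref{thm:eep} extends $A$ and $u$ to a small type $\bar A$ and a weak equivalence $v\co\bar A\to B$. By stability, $\isEquiv(v)$ restricts to $\isEquiv(u)$, and $w$ extends by Proposition~\ref{prop:equiv}(iii).
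\end{proof}

\section{$\mathsf{W}$-types and homotopy pushouts}
\label{sec:inductive}

We begin with $\mathsf{W}$-types, whose fibrancy was proved classically in~\cite{BM}. Let $A$ be a type over $\Gamma$ and $B$ a type over $\Gamma.A$. For a family $X$ over $\Gamma$, put $PX=\Sigma_{a:A}(B(a)\to X)$. The presheaf model has a stable initial algebra $\sup\co PW\to W$, whose elements are the hereditarily natural well-founded trees~\cite{MP}. The map $\sup$ is invertible, so $W$ is also a coalgebra.

Let $c\co X\to PX$ be a coalgebra. For $x\in X(\gamma)$, write $c(x)=(a_x,f_x)$. The \emph{children} of $x$ are the elements $f_x(\theta,b)\in X(\gamma\theta)$, for $b\in B(\gamma\theta,a_x\theta)$. The \emph{accessible} elements are defined inductively: $x$ is accessible if all its children are. If every element is accessible, then the recursion $h(x)=\sup(a_x,h\circ f_x)$ defines the unique coalgebra map $h\co X\to W$. Here the naturality of $c$ gives $h(x\theta)=h(x)\theta$ for the underlying trees, which are therefore hereditarily natural.

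\begin{lemma}
\label{lem:W}
Every acyclic map of coalgebras $j\co W\to X$ has a retraction, namely the unique coalgebra map $X\to W$.
\end{lemma}

\begin{proof}
We show that every element of $X$ is accessible. The elements $j(w)$ are accessible, by induction on $w$. Since $j$ is acyclic, its image meets every connected component of $\Gamma.X$. So it suffices to prove the following, by induction on the accessibility of $y$: every simplex $x$ of $\Gamma.X$ in the component of $y$ is accessible.

Let $Z$ be the simplicial set of pairs $(x,b)$ with $x\in X(\gamma)$ and $b\in B(\gamma,a_x)$. The projection $Z\to\Gamma.X$ is a Kan fibration. The formula $k(x,b)=f_x(1,b)$ defines a second simplicial map $k\co Z\to\Gamma.X$, and the children of $x$ are the simplices $k(x\theta,b)$. Given such a child, take a zigzag of edges from a vertex of $x\theta$ to a vertex $y\nu$ of $y$. Lift it to $Z$, starting at the corresponding vertex of $(x\theta,b)$. The lift ends at some $(y\nu,b')$, so $k(x\theta,b)$ lies in the component of the child $k(y\nu,b')$ of $y$. It is accessible by the induction hypothesis. Hence $x$ is accessible.

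We obtain $h\co X\to W$, and $hj=1$ because $W$ has only one coalgebra endomorphism.
\end{proof}

\begin{theorem}
\label{thm:W}
The family $W$ is a stable type, and it is small if $A$ and $B$ are. Hence the model has strictly stable $\mathsf{W}$-types, with the judgemental computation rule.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:model}, there is an acyclic decidable inclusion $j\co W\to X$ into a type. Then $PX$ is a type, so $Pj\circ\sup^{-1}\co W\to PX$ extends along $j$ to a coalgebra structure on $X$. By Lemma~\ref{lem:W}, $W$ is a retract of $X$. Hence $W$ is Kan.

It follows that $EW$ is a stable type and that $m\co W\to EW$ is acyclic. We repeat the argument with $j=m$, now choosing the coalgebra structure stably by Theorem~\ref{thm:coherence}(iii). The resulting retraction $EW\to W$ is a rectifier, and it is stable by its uniqueness. Smallness and the rules are inherited from the presheaf model.
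\end{proof}

We turn to homotopy pushouts. As in~\cite{LS}, they will be fibrant replacements of double mapping cylinders. The usual fibrant replacement is not stable, and it need not preserve smallness over a large base. This problem is solved for cubical sets in~\cite{CHM}. Here we solve it by applying the replacement only over simplices.

Let the input $d$ be a span of types $A\xleftarrow{f}C\xrightarrow{g}B$ over $\Gamma$. Let $Q_d$ be the pointwise pushout of $C\times\bd[1]\subseteq C\times\Delta[1]$ along $f+g$. It is a stable family. Applying~\eqref{equ:fact} to its projection gives a type $R_d$ and a weak equivalence $r_d\co Q_d\to R_d$. For $h\co X\to\Gamma$, functoriality gives a map of families $\kappa_h\co R_{d[h]}\to R_d[h]$ such that
\begin{equation}
\label{equ:kappa}
\kappa_h\circ r_{d[h]}=r_d[h],\qquad \kappa_1=1,\qquad \kappa_{hh'}=\kappa_h[h']\circ\kappa_{h'}.
\end{equation}
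The next lemma reflects the fact that $\Gamma.Q_d\to\Gamma$ is sharp in the sense of Rezk~\cite{Rezk}.

\begin{lemma}
\label{lem:sharp}
The maps $\kappa_h$ are acyclic.
\end{lemma}

\begin{proof}
It suffices to show that $r_d[h]$ is acyclic. Factor $h$ as a weak equivalence $X\to Y$ followed by a Kan fibration $p\co Y\to\Gamma$. By right properness, $r_d[p]$ is acyclic, and so is $X.D[h]\to Y.D[p]$ for $D=A,B,C,R_d$. The latter then holds also for $D=Q_d$, by the gluing lemma in the injective model structure. We conclude by 3-for-2.
\end{proof}

\begin{proposition}
\label{prop:replacement}
There are a stable type $\Po_d$ and a stable acyclic decidable inclusion $Q_d\to\Po_d$. If $A$, $B$ and $C$ are small, then so is $\Po_d$.
\end{proposition}

\begin{proof}
We first define, for each span $d$ over a simplex $\Delta[n]$, a type $F_d$ and a factorisation
\[
Q_d\xrightarrow{\ e_d\ }F_d\xrightarrow{\ v_d\ }R_d
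\]
of $r_d$, with $v_d$ acyclic, such that for all face operators $\delta$
\begin{equation}
\label{equ:faces}
F_d[\delta]=F_{d[\delta]},\qquad e_d[\delta]=e_{d[\delta]},\qquad v_d[\delta]=\kappa_\delta\circ v_{d[\delta]}.
\end{equation}
We use recursion on $n$. By~\eqref{equ:kappa} and Remark~\ref{rem:local}, the right-hand sides of~\eqref{equ:faces} for the proper faces $\delta$ glue to a type $F'$ over $\bd[n]$ and a factorisation
\[
Q_d|_{\bd[n]}\longrightarrow F'\xrightarrow{\ u\ }R_d|_{\bd[n]}
\]
of the restriction of $r_d$. The map $u$ is acyclic over each proper face by Lemma~\ref{lem:sharp}, hence acyclic by Lemma~\ref{lem:local-weq}. Theorem~\ref{thm:eep} gives $F_d$ and $v_d$, and its part~(ii) gives $e_d$. If $d$ is small then so is $R_d$, because the base is a simplex. Hence $F_d$ is small, by induction.

Now let $d$ be a span over any $\Gamma$. By~\eqref{equ:faces} and the description of $L\Gamma$ as a colimit, the types $F_{d[\gamma]}$ glue to a type $\tilde F_d$ over $L\Gamma$. The maps $e_{d[\gamma]}$ and $\kappa_\gamma\circ v_{d[\gamma]}$ glue to a factorisation
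\[
Q_d[\eps]\xrightarrow{\ \tilde e_d\ }\tilde F_d\xrightarrow{\ \tilde v_d\ }R_d[\eps]
\]
of $r_d[\eps]$, and $\tilde v_d$ is acyclic by Lemmas~\ref{lem:sharp} and~\ref{lem:local-weq}. Put
\[
q_d=\Psi(\tilde e_d)\circ\eta\co Q_d\to\Psi\tilde F_d.
\]
Then $\Psi(\tilde v_d)\circ q_d=\eta\circ r_d$ is acyclic by Lemma~\ref{lem:eta}, and $\Psi(\tilde v_d)$ is acyclic by Lemma~\ref{lem:Psi}. So $q_d$ is acyclic.

By construction, $\tilde F_{d[h]}=\tilde F_d[Lh]$ and $\tilde e_{d[h]}=\tilde e_d[Lh]$. Hence $\Psi\tilde F_d$ and $q_d$ are stable. We take $\Po_d=M_{q_d}$, with the inclusion $m$. It has the required properties by Lemmas~\ref{lem:M}, \ref{lem:Psi} and~\ref{lem:rectifiers}.
\end{proof}

\begin{theorem}
\label{thm:pushouts}
The types $\Po_d$ are strictly stable homotopy pushouts in the sense of~\cite[Section~6.8]{HoTT}. As there, the computation rules are judgemental for the point constructors and propositional for the path constructor.
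\end{theorem}

\begin{proof}
The map $Q_d\to\Po_d$ provides $\inl$, $\inr$ and, for $c:C$, a path from $\inl(fc)$ to $\inr(gc)$. Pairing this path with $S=\varnothing$ gives a term $\glue(c)$ of the identity type.

Let $D$ be a type over $\Gamma.\Po_d$. For $w:\Id(x,y)$ in $\Po_d$, write $|w|$ for its underlying path. For $z:D(x)$ and $z':D(y)$, we use $\mathsf{J}$ to define
\[
k_w\co\Id_{D(y)}(w_*z,z')\to\Path_{D[|w|]}(z,z'),
\]
taking $k_{\refl}$ to be the projection from $\Id$ to $\Path$. This projection is acyclic, so it is stably an equivalence by Proposition~\ref{prop:equiv}(iii) and Theorem~\ref{thm:coherence}(ii). By $\mathsf{J}$, every $k_w$ is an equivalence. Again by $\mathsf{J}$, for each section $s$ of $D$ the term $k_w(\apd_s(w))$ is propositionally equal to $s\circ|w|$, since both are the constant path when $w=\refl$.

The remaining premises of the elimination rule are terms $l(a):D(\inl\,a)$, $r(b):D(\inr\,b)$ and $p(c):\Id(\glue(c)_*\,l(fc),r(gc))$. The terms $l$, $r$ and $k_{\glue(c)}(p(c))$ form a section of $D$ over $\Gamma.Q_d$. By Theorem~\ref{thm:coherence}(iii), it has a stable extension $s$ to $\Gamma.\Po_d$. Then $s\circ\inl=l$, $s\circ\inr=r$ and $s\circ|\glue(c)|=k_{\glue(c)}(p(c))$ hold strictly. As $k_{\glue(c)}$ is an equivalence, $\apd_s(\glue(c))$ is propositionally equal to $p(c)$.
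\end{proof}

\section{The comprehension category of cofibrant simplicial sets}
\label{sec:split}

Let $\mathcal{C}$ be the comprehension category of~\cite{GH}. Its base is the category $\SSet_{\mathsf{cof}}$ of cofibrant simplicial sets, and its types are the Kan fibrations between these. We first observe that its basic constructors agree with ours up to weak equivalence, and then determine when it can be split.

\begin{remark}
Let $A$ over $\Gamma$ and $B$ over $\Gamma.A$ be types of $\mathcal{C}$. Put $A'=EA$. Factoring $\Gamma.A.B\to\Gamma.A'$ gives a type $B'$ over $\Gamma.A'$ in our sense, with a weak equivalence $\Sigma_AB\to\Sigma_{A'}B'$. By right properness, $B\to B'[m]$ is acyclic. Both maps in
\[
\Pi_AB\longrightarrow\Pi_A(B'[m])\longleftarrow\Pi_{A'}B'
\]
are acyclic. For the first, each $\Delta[n].A[\gamma]$ is cofibrant~\cite[Lemma~2.1]{GH}, so $\Pi_A$ preserves trivial Kan fibrations and Ken Brown's lemma applies. The second has boundary fillers by Corollary~\ref{cor:union}(ii). The $\Pi$-type of $\mathcal{C}$ is a cofibrant replacement of $\Pi_AB$, so it is weakly equivalent to ours. The identity types of $\mathcal{C}$ are path types, and they are compared with ours by~\eqref{equ:refl}.
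\end{remark}

It is noted in~\cite{GH,GSS} that $\SSet_{\mathsf{cof}}$ cannot be shown to be closed under dependent products, so that the coherence theorem of~\cite{LW} does not apply. The next theorem shows that this obstructs every method of splitting that keeps the base.

\begin{theorem}
\label{thm:wlem}
The following are equivalent.
\begin{enumerate}[(i)]
\item For every bounded formula $\varphi$, we have $\neg\varphi\vee\neg\neg\varphi$.
\item For all maps $B\to A\to X$ in $\SSet_{\mathsf{cof}}$, the dependent product $\Pi_AB$ formed in $\SSet_{/X}$ is cofibrant.
\item $\mathcal{C}$ is equivalent over $\SSet_{\mathsf{cof}}$ to a split comprehension category with strictly stable $\Pi$-types satisfying the judgemental $\beta$-rule.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume~(i). An $n$-simplex of $\Pi_AB$ is a pair $(x,s)$, with $x\in X_n$ and $s\co x^*A\to B$ a map over $A$. It suffices to decide, for each surjection $\sigma\co[n]\to[k]$, whether $(x,s)$ is in the image of $\sigma$. Such questions are decidable in cofibrant simplicial sets~\cite[Lemma~1.1]{GH}, so we may assume that $x=x'\sigma$. We must then decide whether $s$ factors through the epimorphism $x^*A\to x'^*A$. This map is a pullback of $\sigma$, so it is a pushout of a coproduct of degeneracy maps~\cite[Proposition~1.2]{GH}. Hence there is a set-indexed family of simplices $a_i$ and surjections $\sigma_i$ such that $s$ factors if and only if each $s(a_i)$ is in the image of $\sigma_i$. Each of these conditions is decidable. Their conjunction is therefore equivalent to the negation of the bounded formula saying that one of them fails, and so it is decidable by~(i). This proves~(ii).

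Assume~(ii). Then $\SSet_{\mathsf{cof}}$ has finite limits and dependent products, so $\mathcal{C}$ satisfies condition~(LF) of~\cite{LW}. Under this condition, the main theorem of~\cite{LW} replaces a comprehension category with weakly stable $\Pi$-types by an equivalent split one, over the same base, with strictly stable $\Pi$-types. As $\mathcal{C}$ has weakly stable $\Pi$-types~\cite[Theorem~8.1]{GH}, we obtain~(iii).

Assume~(iii). Let $I$ be the discrete simplicial set on $\{0\mid\varphi\}$, and let $K$ be the codiscrete simplicial set with $K_n=\{0,1\}^{n+1}$. Both are cofibrant Kan complexes, so up to isomorphism they are closed types of the split comprehension category. Let $N$ be the cofibrant simplicial set underlying their function type $I\to K$. By strict stability, abstraction and application give maps
\[
\SSet(\Delta[n]\times I,K)\longrightarrow\SSet(\Delta[n],N)\longrightarrow\SSet(\Delta[n]\times I,K)
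\]
which are natural in $[n]$. Their composite is the identity, by the $\beta$-rule. So $K^I$ is a retract of $N$, and hence it is cofibrant. The edge of $K^I$ given by the constant function $I\to K_1$ with value $(0,1)$ is degenerate if and only if $\neg\varphi$. Deciding whether it is degenerate proves~(i).
\end{proof}

Condition~(i) implies the weak limited principle of omniscience, and so it is not provable in CZF.

\section{Conclusions and future work}
\label{sec:conclusion}

Our results combine into the following strict counterpart of~\cite[Theorem~8.1]{GH}.

\begin{theorem}
\label{thm:main}
In CZF, simplicial sets and rectified fibrations form a category with families which has the following strictly stable structure:
\begin{itemize}
\item the types $0$, $1$ and $\mathbb{N}$, and $+$-types;
\item $\Sigma$-types and $\Pi$-types, with judgemental $\beta$- and $\eta$-rules;
\item identity types, with the judgemental computation rule, and function extensionality;
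\item homotopy pushouts;
\item for each inaccessible set $\mathsf{u}$, a univalent universe $\U$ which classifies all small types and is strictly closed under these constructors.
\end{itemize}
If $\mathsf{u}\in\mathsf{u}'$ are inaccessible, then $\U\subseteq\U'$ and $\U$ has a code in $\U'$. If $\mathsf{W}$-types of sets exist, then the model has $\mathsf{W}$-types, and $\U$ is closed under them when $\mathsf{u}$ is.

A map between types is an equivalence in the model if and only if it is a Kan--Quillen weak equivalence. Every Kan fibration is weakly equivalent over its base to a type, and under excluded middle it is isomorphic to one.
\end{theorem}

\begin{proof}
The constructors are given by Theorems~\ref{thm:formers}, \ref{thm:W} and~\ref{thm:pushouts} and Proposition~\ref{prop:equiv}. The universe is a univalent type by Theorems~\ref{thm:fibrant} and~\ref{thm:univalent}. Terms of $\U$ correspond bijectively and naturally to small types. The constructors are defined without reference to $\mathsf{u}$ and preserve smallness, so they induce operations on codes which commute strictly with $\El$ and with the inclusions $\U\subseteq\U'$. If $\mathsf{u}\in\mathsf{u}'$, then each $\U_n$ lies in $\mathsf{u}'$, which gives the code for $\U$. The final assertions follow from Proposition~\ref{prop:equiv}(i), Proposition~\ref{prop:types} and Theorem~\ref{thm:model}.
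\end{proof}

Many higher inductive types can be built from pushouts inside the type theory, including suspensions, spheres, sequential colimits and truncations~\cite{Rij}, although some of their computation rules are then only propositional. We have not treated a general scheme of recursive higher inductive types such as that of~\cite{LS}. Another natural question is whether rectifiers can be combined with the cobar construction to give a constructive version of Shulman's models in simplicial presheaves~\cite{Shu}.

\end{document}
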